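# Exact minimax constants and sharp adaptation under $L^q$ loss

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pinsker found the exact asymptotic minimax risk for quadratic loss on $L^2$-Sobolev balls, and Efromovich and Pinsker attained it without knowing the ball. We prove that an exact constant exists, and that it can be attained adaptively, for every $L^q$ loss with $1\le q<\infty$. This holds in every dimension, for Hölder, Nikol'skii, Sobolev and bounded-variation balls throughout the dense zone. For Hölder balls and many Sobolev balls we also compute the exact effect of a varying noise level, with an application to density estimation in total variation.

## 1. Introduction

### Setting

On $\mathbb T=(\mathbb R/\mathbb Z)^d$ we observe $dY=f\,dx+\varepsilon\,dW$, where $dW$ is white noise. For $s=m+\alpha>0$, with $m$ an integer and $0\le\alpha<1$, put
$$T_hf=\begin{cases}\nabla^mf,&\alpha=0,\\ |h|^{-\alpha}\big(\nabla^mf(\cdot+h)-\nabla^mf\big),&\alpha>0,\end{cases}\qquad N(f)=\sup_{h\in\mathbb R^d\setminus\{0\}}\|T_hf\|_p .$$
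Here $1\le p\le\infty$, and tensors carry the Euclidean norm.

For integer $s$, the set $B(L)=\{f:N(f)\le L\}$ is a Sobolev ball. When $p=1$ we allow $\nabla^mf$ to be a measure, so bounded variation is included. For other $s$ it is a Nikol'skii ball, which is a Hölder ball when $p=\infty$.

Fix $1\le q<\infty$ and set
$$R(\varepsilon,L)=\inf_{\hat f}\sup_{f\in B(L)}E\|\hat f-f\|_q^q,\qquad \beta=\frac{2s}{2s+d},\qquad\gamma=\frac{q(1-\beta)}p .$$
Call $(s,p)$ *admissible* if
$$s>d\,\max(1,q/2)\,(1/p-1/q).$$
This is the usual dense zone, $\gamma<1$, together with compact embedding in $L^q$. It includes all $s>0$ when $p\ge q$.

### Previous results

The rate $R\asymp\varepsilon^{q\beta}$ is classical [2, 17], and it can be attained adaptively up to constant factors [12, 14, 15]. Exact asymptotics are known in the following cases.

- **Quadratic loss on ellipsoids.** Pinsker [19] found the constant, and Efromovich and Pinsker [8] attained it adaptively. Efromovich [7] computed the *coefficient of difficulty* by which biased sampling changes it.
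- **Sequence-space bodies.** Donoho and Johnstone [5, 6] reduced the risk over $\ell^p$ balls, and the quadratic risk over Besov bodies, to minimax Bayes problems. Zhang [21] attained the latter adaptively. Besov bodies correspond to function balls only up to equivalence of norms, which loses the constant.
- **Sup-norm loss.** See Korostelev [13], Donoho [4] and Tsybakov [20].
- **Analytic functions under $L^q$ loss.** See Guerre and Tsybakov [11]. There the bias is negligible.

To my knowledge, two questions have remained open. Does $\varepsilon^{-q\beta}R$ converge on these balls beyond the Hilbert case? Is adaptation to the exact risk possible when $q\ne2$? The historical account in [15, §1.3] records such adaptation only for $L^2$ and sup-norm loss. One obstacle is that general rules for selecting among estimators lose a factor 3 when $q\neq2$ [3, 9].

### New results

Both questions have a positive answer.

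**Theorem 1 (exact constant).** For every admissible $(s,p)$ there is $\kappa=\kappa(d,s,p,q)\in(0,\infty)$ such that, for every $L>0$,
$$R(\varepsilon,L)=(\kappa+o(1))\,L^{q(1-\beta)}\varepsilon^{q\beta}\qquad(\varepsilon\to0).$$

**Theorem 2 (sharp adaptation).** There is one estimator $\hat f$, depending only on $Y,\varepsilon,d,q$, such that for every admissible $(s,p)$ and every $L>0$,
$$\sup_{f\in B(L)}E\|\hat f-f\|_q^q=(1+o(1))\,R(\varepsilon,L).$$

**Theorem 3 (coefficient of difficulty).** Let $\sigma,\omega$ be known positive continuous functions on $\mathbb T$. Observe $dY=f\,dx+\varepsilon\sigma\,dW$ and use the loss $\int\omega|\hat f-f|^q$. Let $(s,p)$ be admissible, and assume one of the following:

1. $s$ is an integer and $d=1$;
2. $s$ is an integer and $p=2$;
3. $s$ is not an integer and $p=\infty$.

Then the minimax risk over $B(L)$ is
$$(\kappa+o(1))\,\big\|\omega\sigma^{q\beta}\big\|_{1/(1-\gamma)}\,L^{q(1-\beta)}\varepsilon^{q\beta}.\tag{1}$$
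The lower bound holds for all admissible $(s,p)$.

Theorem 2 rests on removing the factor 3.

**Theorem 4 (selection with leading constant one).** There are a selection rule and a function $\delta(\varepsilon)\to0$, depending only on $d$ and $q$, with the following property. Given $Y$ and any set $G\subset L^q$ with $1\le|G|\le1/\varepsilon$, the rule returns $\hat g\in G$ such that
$$E\|\hat g-f\|_q^q\le(1+C\delta(\varepsilon))\min_{g\in G}\|g-f\|_q^q+C\delta(\varepsilon)\,\varepsilon^{q\beta}$$
for all admissible $(s,p)$, all $f\in B(L)$ and all $\varepsilon\le1/C$. Here $C=C(d,s,p,q,L)$.

**Corollary 5 (total variation).** Let $d=q=1$ and $s-1/p>1/2$, with $s$ an integer or $p=\infty$. Let $w$ be a known positive Lipschitz function on $\mathbb T$. Observe $n$ independent points with density $wf/\mu$, where $\mu=\int wf$ and $f\in B(L)$ is a probability density. Put $\Gamma(f)=\|(\mu f/w)^{\beta/2}\|_{1/(1-\gamma)}$. Then
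$$\lim_{n\to\infty}n^{s/(2s+1)}\inf_{\hat f}\sup_f\frac{E\|\hat f-f\|_1}{\Gamma(f)}=\kappa L^{1/(2s+1)}.$$
For direct data ($w\equiv1$), the same limit holds with $\Gamma(f)$ omitted.

No closed form for $\kappa$ is claimed. For integer $s$, Section 3 expresses it as a supremum of finite Bayes problems. The estimators are not claimed to be computationally efficient, and those of Theorem 3 and Corollary 5 use $(s,p,L)$.

### Method

Efromovich [7] uses two devices. One is the *restricted minimax* problem, in which the low-frequency part of $f$, the anchor, is known. The other, in the tradition of [10], cuts the domain into cells with flat-top cutoffs, freezes the Fisher information on each cell, and allocates the smoothness budget among the cells. In [7] the problem on a cell is then solved by Pinsker's Gaussian prior.

Our observation is that the first device lets the second work with an *unknown* least favourable prior. Functions with a common anchor can be glued with almost no increase of $N$. A hard problem at one noise level therefore reproduces itself at all much smaller levels.

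Theorem 4 uses Gaussian deconvolution of the loss, an idea from norm estimation [16]. It also uses level-dependent thresholds as in [2], and a comparison across scales in the spirit of [14].

## 2. Preliminaries

The pair $(s,p)$ is admissible throughout. Constants $C,c>0$ may depend on $d,s,p,q,L$. An event is *negligible* if its probability is $O(\varepsilon^A)$ for every $A$, uniformly over $f\in B(L)$. Estimators may be randomized; by convexity this does not change minimax risks.

**Simulation.** An observation at noise level $\varepsilon$ can be split into independent observations at levels $\varepsilon_1,\varepsilon_2$ whenever $\varepsilon_1^{-2}+\varepsilon_2^{-2}=\varepsilon^{-2}$. If $U$ is a linear contraction between $L^2$ spaces, then adding to $UY$ independent Gaussian noise of covariance $\varepsilon^2(I-UU^*)$ gives an observation of $Uf$ at level $\varepsilon$. The risk $R$ is nondecreasing in both arguments, and
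$$R(t\varepsilon,tL)=t^qR(\varepsilon,L).\tag2$$

**Approximation.** Fix a smooth even $\varphi:\mathbb R^d\to[0,1]$, supported in $(-\frac12,\frac12)^d$ and equal to 1 near 0. Let $K_j$ be the Fourier multiplier $\varphi(2^{-j}\cdot)$, and let $\Delta_j=K_j-K_{j-1}$. Both multipliers are bounded by 1 and involve at most $2^{jd}$ frequencies. We use the standard Jackson inequality
$$\|\Delta_jf\|_p\le C2^{-js}N(f)\qquad(j\ge1).\tag3$$

Let $J_D$ be the product Fejér operator of degree $D$. Let $\Pi_M$ be the projection onto frequencies in $[-M,M]^d$, and put $\ell=\lceil s\rceil-1$. Summing (3) with the Bernstein–Nikol'skii inequalities gives
$$\|f-J_Df\|_q+\|f-J_Df\|_{W^{\ell,p}}\le C(1+D)^{-c}N(f)\qquad(D\ge0),\tag4$$
$$\|f\|_{W^{\ell,p}}\le CM^{\ell-s}N(f)\qquad\text{if }\Pi_Mf=0.\tag5$$

Write $B_D(L)$ for the trigonometric polynomials of degree at most $D$ in $B(L)$. The operator $J_D$ is an $L^2$ contraction and maps $B(L)$ into $B_D(L)$. Any estimator for $B_D(L)$ can thus be applied to a simulated observation of $J_Df$. By (4), the $q$th root of its maximal risk on $B(L)$ exceeds that on $B_D(L)$ by at most $CD^{-c}$. We call this the *Fejér reduction*.

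**Cutoffs.** Let $\chi\in C_c^\infty(\mathbb R^d)$ and let $v$ be periodic. The commutator $[T_h,\chi]v=T_h(\chi v)-\chi T_hv$ vanishes outside $\operatorname{supp}\chi\cup(\operatorname{supp}\chi-h)$, and
$$\|[T_h,\chi]v\|_{L^p(\mathbb R^d)}\le C_\chi\|v\|_{W^{\ell,p}}\qquad\text{uniformly in }h.\tag6$$
The constant depends on $\chi$ only through $\|\chi\|_{C^{m+1}}$ and the diameter of its support.

To see this, note that $r=\nabla^m(\chi v)-\chi\nabla^mv$ involves only derivatives of $v$ of order below $m$. If $\alpha=0$, the commutator is $r$. Otherwise it equals
$$|h|^{-\alpha}\big\{(\chi(\cdot+h)-\chi)\nabla^mv(\cdot+h)+r(\cdot+h)-r\big\},$$
and the term in braces has norm at most $C_\chi\min(1,|h|)\|v\|_{W^{m,p}}$. The same bound holds on $\mathbb T$ for $\chi\in C^\infty(\mathbb T)$.

**A pilot estimator.** Let $Y,Y'$ be independent observations at level $\varepsilon$, with noises $W,W'$. Put $\tau_j=\varepsilon2^{jd/2}$. Let $j_*$ be the least $j\ge0$ with $2^{-js}\le\tau_j$, so that $\tau_{j_*}\asymp\varepsilon^\beta$. With $S_t(y)=\operatorname{sign}(y)(|y|-t)_+$ applied pointwise, define
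$$H_{j,k}=\sum_{i>k}S_{i\tau_{j+i}}(\Delta_{j+i}Y'),\qquad\tilde f_{j,k}=K_{j+k}Y+H_{j,k}.$$
Set $H_{j,k}=0$ if the series diverges in $L^q$. Also put
$$Z_l=2^{-ld/2}\Delta_lW',\qquad V_{j,i}=\big\|(|Z_{j+i}|-i)_+\big\|_q.$$
Each $Z_l(x)$ is centred Gaussian with variance at most 1. Hence, for $r\ge q$,
$$(EV_{j,i}^r)^{1/r}\le C_re^{-i^2/(2r)}.\tag7$$

**Lemma 6.** For $f\in B(L)$, $j\ge j_*$ and $k\ge0$,
$$\|K_{j+k}f+H_{j,k}-f\|_q\le\tau_j\Big(C2^{-ck}+\sum_{i>k}2^{id/2}V_{j,i}\Big).\tag8$$
In particular, $(E\|\tilde f_{j,0}-f\|_q^r)^{1/r}\le C_r\tau_j$ for every $r\ge1$.

*Proof.* We have $|S_t(a+z)-a|\le\min(|a|,2t)+(|z|-t)_+$. The second term produces the sum in (8).

For the first term, put $\theta=\min(1,p/q)$. By (3) and $2^{-js}\le\tau_j$,
$$\big\|\min(|\Delta_{j+i}f|,2i\tau_{j+i})\big\|_q\le(2i\tau_{j+i})^{1-\theta}\|\Delta_{j+i}f\|_p^\theta\le C\tau_j\,i\,2^{-i(\theta s-(1-\theta)d/2)}.$$
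Since $\gamma<1$, we have $\theta s>(1-\theta)d/2$. Summing over $i>k$ gives (8).

The last claim follows from (7), since $\varepsilon K_jW(x)$ has variance at most $\tau_j^2$. ∎

## 3. Anchoring and gluing

Define
$$\kappa=\limsup_{\varepsilon\to0}\varepsilon^{-q\beta}R(\varepsilon,1),$$
which is finite by Lemma 6. We first show that revealing the anchor does not change this number.

**Lemma 7.** For every $M$ and every $\delta>0$ there are $\varepsilon_0>0$ and a finitely supported prior $\pi$ on trigonometric polynomials in $B(1)$ such that:

- $\Pi_Mf$ is the same for all $f$ in the support of $\pi$;
- the Bayes risk of $\pi$ at level $\varepsilon_0$ is at least $(1-\delta)\kappa\varepsilon_0^{q\beta}$.

*Proof.* Write $\Pi=\Pi_M$. Let $R^M(\varepsilon,L)$ be the supremum, over $D$ and $a$, of the minimax risks of the slices $\{f\in B_D(L):\Pi f=a\}$. It also satisfies (2).

Fix $\eta>0$ and a finite $\eta/3$-net $A$ of $\Pi B(1)$ for the seminorm $N$. Let $f\in B_D(1)$ with $D\ge M$, and let $\hat a\in A$ minimize $N(\Pi Y-a)$. Outside the negligible event $N(\varepsilon\Pi W)>\eta/3$, we have $N(\Pi f-\hat a)\le\eta$. Then $f'=f-\Pi f+\hat a$ lies in the slice of $B_D(1+\eta)$ with anchor $\hat a$.

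The data $(I-\Pi)Y$ are independent of $\Pi Y$. Adding $\hat a$ and fresh low-frequency noise turns them into an observation of $f'$. Apply a nearly minimax estimator $\hat f'$ for the slice, and return $\hat f'-\hat a+\Pi Y$. The error is $\hat f'-f'+\varepsilon\Pi W$.

By (4), the slices with anchors in $A$ are bounded in $L^q$, uniformly in $D$. So we may take $\hat f'$ uniformly bounded in $L^q$, and the negligible event contributes $O(\varepsilon^q)$ to the risk. The Fejér reduction with $D\to\infty$ now gives
$$R(\varepsilon,1)^{1/q}\le R^M(\varepsilon,1+\eta)^{1/q}+O(\varepsilon).$$
Using (2) and letting $\eta\to0$, we obtain $\limsup\varepsilon^{-q\beta}R^M(\varepsilon,1)\ge\kappa$.

Finally, the minimax risk of a slice is the supremum of the Bayes risks of finitely supported priors. Indeed, a slice is compact and finite-dimensional, so estimators can be clipped to a fixed bound. Their risk functions are then equicontinuous, and the minimax theorem for finite parameter sets applies to a fine net. ∎

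**Proposition 8.** Consider the model of Theorem 3, with any admissible $(s,p)$, and put $\Phi=\omega\sigma^{q\beta}$. For every $\eta>0$ and all small $\varepsilon$ there is a finitely supported prior on $B(L)$ with Bayes risk at least
$$\big(\kappa L^{q(1-\beta)}\|\Phi\|_{1/(1-\gamma)}-\eta\big)\varepsilon^{q\beta}.$$
Its support consists of functions in $C_c^\infty((0,1)^d)$ with $\|f\|_\infty=O(\varepsilon^\beta)$.

*Proof.* **Construction.** Partition $[0,1]^d$ into equal cubes $Q$. Let $\sigma_Q,\omega_Q$ be the minima of $\sigma,\omega$ on $Q$. Choose budgets $t_Q>0$ with
$$[t]_p:=\Big(\sum_Q|Q|t_Q^p\Big)^{1/p}<L,$$
where $[t]_\infty=\max_Q t_Q$. Fix $\delta>0$ and choose two kinds of cutoff:

- $\zeta_Q\in C_c^\infty(\operatorname{int}Q)$, with values in $[0,1]$, equal to 1 on a cube of volume $(1-\delta)|Q|$;
- a nonnegative $\chi\in C_c^\infty(\mathbb R^d)$, equal to 1 on a cube $I$ of volume $1-\delta$, whose translates $\chi_b=\chi(\cdot-b)$, $b\in\mathbb Z^d$, sum to 1.

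Now take $M$ large, as specified below, and take $\pi,\varepsilon_0$ from Lemma 7. The Bayes risk of $\pi$ is $\int_{\mathbb T}\rho$, where $\rho(x)$ is the Bayes risk for estimating $f(x)$. After translating the prior, we may assume $\int_I\rho\ge(1-\delta)\int_{\mathbb T}\rho$.

For each $Q$, let $k=k_Q$ be the least integer with
$$\varepsilon\sigma_Qk^{s+d/2}/t_Q\ge\varepsilon_0.$$
Then $k\to\infty$ and $k^{-s}\sim(\varepsilon\sigma_Q/(\varepsilon_0t_Q))^\beta$ as $\varepsilon\to0$. Draw independent $f_{Q,b}\sim\pi$ for $b\in(\mathbb Z/k\mathbb Z)^d$, and set
$$F_Q=\sum_{b\in\mathbb Z^d}\chi_bf_{Q,b},\qquad g_Q(x)=k^{-s}F_Q(kx),\qquad f=\sum_Qt_Q\zeta_Qg_Q.$$
Clearly $\|f\|_\infty=O(\varepsilon^\beta)$.

**The prior lies in $B(L)$.** We have $\|g_Q\|_{W^{\ell,p}}=O(k^{\ell-s})\to0$. So by (6), uniformly in $h$ and in the draws,
$$T_hf=\sum_Qt_Q\zeta_Q\,(T_{kh}F_Q)(k\,\cdot)+o(1)\qquad\text{in }L^p.$$
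Fix $f_0$ in the support of $\pi$. Since $F_Q=f_0+\sum_b\chi_b(f_{Q,b}-f_0)$,
$$T_{kh}F_Q=\sum_b\chi_bT_{kh}f_{Q,b}+\sum_b[T_{kh},\chi_b](f_{Q,b}-f_0).\tag9$$

The common anchor gives $\Pi_M(f_{Q,b}-f_0)=0$. The terms of the second sum have bounded overlap. By (5) and (6), that sum, evaluated at $kx$, has $L^p(\mathbb T)$ norm at most $C_\chi M^{\ell-s}$.

For $p=\infty$, the first sum in (9) is bounded by 1. For $p<\infty$, Jensen's inequality bounds its $p$th power by $\sum_b\chi_b|T_{kh}f_{Q,b}|^p$. By periodicity, each term has integral $\|T_{kh}f_{Q,b}\|_p^p\le1$ over $\mathbb R^d$. Only $(|Q|+o(1))k^d$ terms meet $kQ$. Therefore
$$N(f)\le[t]_p+C_\chi M^{\ell-s}\sum_Qt_Q+o(1).$$
We choose $M$ so that the first two terms sum to less than $L$.

**The Bayes risk.** Consider an index $b$ such that $\zeta_Q=1$ on $k^{-1}\operatorname{supp}\chi_b$. There are at least $(1-\delta-o(1))|Q|k^d$ such indices.

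Reveal all draws except $f_{Q,b}$, subtract their contributions, and rescale by $y=kx-b$. What remains is an observation of $\chi f_{Q,b}$ with noise level everywhere at least $\varepsilon_0$. The map $v\mapsto\chi v$ is a contraction from $L^2(\mathbb T)$ to $L^2(\mathbb R^d)$, because $\sum_b\chi_b^2\le1$. So this observation can be simulated from an observation of $f_{Q,b}$ on $\mathbb T$ at level $\varepsilon_0$.

On $(b+I)/k$ we have $f(x)=t_Qk^{-s}f_{Q,b}(kx)$. The Bayes risk on this set is therefore at least
$$\omega_Qt_Q^qk^{-sq-d}(1-\delta)^2\kappa\varepsilon_0^{q\beta}.$$
These sets are disjoint, so the total Bayes risk is at least
$$\big((1-\delta)^3-o(1)\big)\,\kappa\,\varepsilon^{q\beta}\sum_Q|Q|\,\omega_Q\sigma_Q^{q\beta}\,t_Q^{q(1-\beta)}.\tag{10}$$

For $p<\infty$ we have $q(1-\beta)=p\gamma$, and we take $t_Q^p$ proportional to $(\omega_Q\sigma_Q^{q\beta})^{1/(1-\gamma)}$. For $p=\infty$ we take $t_Q$ constant. With $[t]_p$ close to $L$, a fine partition and a small $\delta$, (10) gives the claim. ∎

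**Proof of Theorem 1.** Proposition 8 with $\sigma=\omega=L=1$ shows that the lower limit of $\varepsilon^{-q\beta}R(\varepsilon,1)$ is at least its upper limit $\kappa$. General $L$ follows from (2).

To see that $\kappa>0$, run the same construction with $\varepsilon_0=1$ and $\pi$ uniform on $\pm t\cos(2\pi(M+1)x_1)$, for small $t>0$. This prior has a common anchor and positive Bayes risk. ∎

Proposition 8 also proves the lower bound in Theorem 3.

**A variational formula.** For integer $s$,
$$\kappa=\sup_{\varepsilon>0}\ \sup_\pi\ \varepsilon^{-q\beta}\,\mathrm{Bayes}_\varepsilon(\pi),$$
where $\pi$ runs over finitely supported priors on $C_c^\infty((0,1)^d)\cap B(1)$. Proposition 8 gives "$\le$". For "$\ge$", tile $\mathbb T$ with $k^d$ independent copies of $k^{-s}f(k\,\cdot)$, $f\sim\pi$. This prior lies in $B(1)$ and has Bayes risk $k^{-sq}\mathrm{Bayes}_\varepsilon(\pi)$ at level $\varepsilon k^{-s-d/2}$. Let $k\to\infty$.

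## 4. Selection: proof of Theorem 4

After splitting and renaming the noise level, we have two independent observations $Y,Y'$ at level $\varepsilon$, and $|G|\le2/\varepsilon$. Put $\lambda=\log(1/\varepsilon)$ and $e(g)=\|g-f\|_q^q$. Let $j^\circ$ be the least $j$ with $\tau_j\ge1$. Then $j_*\le j^\circ=O(\lambda)$.

**Step 1: deconvolving the loss.** Let $Z$ be standard normal. For each integer $k\ge1$ there is a bounded Lipschitz function $\psi_k$ such that
$$\big|E\{|x+Z|^q+\psi_k(x+Z)\}-|x|^q\big|\le2^{-kdq}(1+|x|^q)\qquad(x\in\mathbb R).\tag{11}$$

Indeed, $|x|^q-E|x+Z|^q$ is continuous and is $o(|x|^q)$ at infinity. So it can be approximated, to half the required accuracy, by a compactly supported continuous function. Approximate that function uniformly by a real function $r$ whose Fourier transform lies in $C_c^\infty$. Then define $\hat\psi_k(t)=e^{t^2/2}\hat r(t)$, so that $E\psi_k(x+Z)=r(x)$.

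Choose $k=k(\varepsilon)\to\infty$ so slowly that $k\le\sqrt\lambda$ and $\operatorname{Lip}\psi_k\le\lambda$. Put $\delta=1/k$. Let $\nu_j\le\tau_{j+k}$ be the standard deviation of $\varepsilon K_{j+k}W(x)$, which does not depend on $x$. Define the statistic
$$\mathcal E_j(g)=\tau_j^q+\|\tilde f_{j,k}-g\|_q^q+\nu_j^q\int\psi_k\Big(\frac{\tilde f_{j,k}-g}{\nu_j}\Big).$$

**Step 2: accuracy.** We claim that, outside a negligible event,
$$(1-\delta)\big(\tau_j^q+e(g)\big)\le\mathcal E_j(g)\le(1+\delta)\big(\tau_j^q+e(g)\big)\tag{12}$$
for all $g\in G$ and all $j_*\le j\le j^\circ$.

For $U=K_l$ or $U=\Delta_l$, Cauchy–Schwarz and interpolation give
$$\|2^{-ld/2}U\|_{L^2\to L^q}\le2^{-ld/\max(q,2)}\le\varepsilon^{c_0}\qquad(l\ge j_*),\tag{13}$$
with some $c_0>0$.

Consider the sum in (8). Its part with $i\le\lambda^{2/3}$ has mean at most $C2^{-k}$, by (7). By (13), this part is a Lipschitz function of $W'$ with constant $\varepsilon^{c_0-o(1)}$. The rest of the sum has mean at most $C\exp(-c\lambda^{4/3})$. Apply Gaussian concentration to the first part and Markov's inequality to the second. Since $2^{-k}=\varepsilon^{o(1)}$, outside a negligible event we get
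$$\|K_{j+k}f+H_{j,k}-f\|_q\le C2^{-ck}\tau_j\qquad(j_*\le j\le j^\circ).\tag{14}$$

Now condition on $Y'$. Write $\tilde f_{j,k}-g=u+\xi$, where $u=K_{j+k}f+H_{j,k}-g$ is fixed and $\xi=\varepsilon K_{j+k}W$. By (11) and $\nu_j\le2^{kd/2}\tau_j$, the conditional mean of $\mathcal E_j(g)$ equals $\tau_j^q+\|u\|_q^q$ up to a relative error $2^{-kdq/2}$.

By (13), the functionals
$$\|u+\xi\|_q\qquad\text{and}\qquad\nu_j^q\int\psi_k\big((u+\xi)/\nu_j\big)$$
are Lipschitz in $W$, with constants $\tau_j\varepsilon^{c_0-o(1)}$ and $\tau_j^q\varepsilon^{c_0-o(1)}$. These constants do not depend on $u$. Outside a negligible event, Gaussian concentration therefore gives two bounds:

- the second functional is within $\tau_j^q\varepsilon^{c_0/2}$ of its mean;
- the first is within $\tau_j\varepsilon^{c_0/2}$ of $(E\|u+\xi\|_q^q)^{1/q}$, a number at most $\|u\|_q+C\tau_{j+k}$.

So $\mathcal E_j(g)$ is within $\varepsilon^{c_0/3}(\tau_j^q+\|u\|_q^q)$ of its conditional mean.

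Finally, (14) gives $\big|\|u\|_q^q-e(g)\big|\le C2^{-ck}(\tau_j^q+e(g))$. All these relative errors are $o(1/k)$. A union bound over the $O(\lambda/\varepsilon)$ pairs $(j,g)$ proves (12).

**Step 3: elimination.** The rule cannot use $j_*$, which is unknown. Put $\bar f=\tilde f_{j^\circ,0}$ and $\varrho=(1+\delta)/(1-\delta)$, and proceed as follows.

1. Keep those $g\in G$ with $\|g-\bar f\|_q\le\min_{g'\in G}\|g'-\bar f\|_q+2/\varepsilon$.
2. For $j=j^\circ,j^\circ-1,\dots,0$ in turn, keep those survivors with $\mathcal E_j(g)\le\varrho\max(0,\min\mathcal E_j)$. The minimum is over the current survivors.
3. Return the first remaining candidate in a fixed ordering of $G$.

Every round keeps its minimizer, so a candidate always remains.

Let $g_*$ minimize $e$ over $G$. By Lemma 6, $\|\bar f-f\|_q$ has bounded moments of all orders. So outside a negligible event, both (12) and $\|\bar f-f\|_q\le1/\varepsilon$ hold. Then $g_*$ survives the initial screening and, by (12), every round with $j\ge j_*$.

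The output $\hat g$ survived round $j_*$, whatever happened in later rounds. Applying (12) at $j_*$ gives
$$\tau_{j_*}^q+e(\hat g)\le\varrho^2\big(\tau_{j_*}^q+e(g_*)\big).$$
On the negligible event, the initial screening still guarantees
$$\|\hat g-f\|_q\le\|g_*-f\|_q+2\|\bar f-f\|_q+2/\varepsilon.$$
Take expectations and use $\tau_{j_*}\asymp\varepsilon^\beta$. ∎

## 5. Adaptation: proof of Theorem 2

Put $\lambda=\log(1/\varepsilon)$, $D=\lceil e^{\lambda^2}\rceil$ and $n=\lceil\lambda^3\rceil$. Consider all triples $(s',p',L')$ with coordinates in $n^{-1}\mathbb Z\cap(0,n]$ and $p'\ge1$, allowing also $p'=\infty$. There are $O(\lambda^{18})$ of them. Write $B'_D$ for the polynomial ball of such a triple.

**The grid is fine enough.** Fix $(s,p,L)$ and take a nearest triple. Thus $s'=s$ if $s$ is an integer, and $p'=\infty$ if $p=\infty$.

For a trigonometric polynomial $g$ of degree at most $D$, we have $\|g\|_\infty\le(2D+1)^d\|g\|_1$. By interpolation, for finite $p$ the norms $\|g\|_p$ and $\|g\|_{p'}$ differ by a factor at most $(2D+1)^{d/n}=1+o(1)$.

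If $\alpha>0$, let $f$ have degree at most $D$ and put $\Omega(h)=\|\nabla^mf(\cdot+h)-\nabla^mf\|_p$. Bernstein's inequality, applied to the second difference, gives
$$\Omega(2h)\ge(2-CD|h|)\,\Omega(h).$$
So doubling $h$ does not decrease $|h|^{-\alpha}\Omega(h)$ as long as $CD|h|\le2-2^\alpha$. Together with periodicity, this restricts the supremum defining $N$ to $c/D\le|h|\le\sqrt d$. The same holds for $s'$. On that range $|h|^{s-s'}=1+o(1)$.

The two seminorms therefore agree up to a factor $1+o(1)$ on polynomials of degree at most $D$. After adjusting $L'$ within the grid,
$$B_D(L)\subset B'_D\subset B_D\big((1+o(1))L\big).\tag{15}$$

**The estimator.** We may assume that the function $\delta(\cdot)$ in Theorem 4 is nondecreasing. Put
$$\eta=\varepsilon\min\{\varepsilon^{-1/2},\ \delta(\sqrt\varepsilon)^{-1/(2q)}\}.$$
Then $\eta\le\sqrt\varepsilon$, $\eta/\varepsilon\to\infty$, and $\delta(\eta)\eta^{q\beta}=o(\varepsilon^{q\beta})$. Split $Y$ into $Y_1$ at level $(1+o(1))\varepsilon$ and $Y_2$ at level $\eta$.

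For every triple in the grid, take an estimator that is minimax on $B'_D$ up to a factor $1+\varepsilon$. Apply it to $Y_1$ through the Fejér reduction. Select among these candidates using $Y_2$ and Theorem 4. Nothing in this construction depends on $(s,p,L)$.

By (15), (2) and $D^{-c}=o(\varepsilon)$, one candidate has maximal risk at most $(1+o(1))R(\varepsilon,L)$ on $B(L)$. Apply Theorem 4 conditionally on $Y_1$. The selected estimator has maximal risk at most
$$(1+o(1))R(\varepsilon,L)+o(\varepsilon^{q\beta}).$$
Since $\kappa>0$, this proves the theorem. ∎

## 6. The upper bound in Theorem 3

Fix a partition into equal cubes $Q$ of side $1/n$, and regard each $Q$ as a torus. Let $N_Q$ be the seminorm on that torus, defined with normalized Lebesgue measure.

Rescale by $F\mapsto n^sF(\cdot/n)$, which multiplies the noise level by $n^{s+d/2}$. Theorems 1 and 2 then give a single estimator on $Q$ such that, at noise level $\eta\to0$ and for each $t>0$,
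$$\sup_{N_Q(F)\le t}E\int_Q|\hat F-F|^q=(\kappa+o(1))\,|Q|\,t^{q(1-\beta)}\eta^{q\beta}.\tag{16}$$

The next lemma uses an estimated anchor to cut $f$ into periodic pieces without enlarging the total budget.

**Lemma 9.** Assume one of the three cases of Theorem 3, and let $\delta>0$. There are a Fourier multiplier $A$ of some finite degree $D$ and a number $\delta'>0$ with the following property. From any trigonometric polynomial $g$ of degree at most $D$ one can construct $Q$-periodic functions $u_Q$ and cutoffs $\chi_Q\in C_c^\infty(\operatorname{int}Q)$ such that:

- $|\chi_Q|\le1$, with equality outside a subset of $Q$ of measure at most $\delta|Q|$;
- if $f\in B(L)$ and $\|g-Af\|_\infty\le\delta'$, then the functions $F_Q=\chi_Q(f-g)+u_Q$ have seminorms $t_Q=N_Q(F_Q)$ with $[t]_p\le L+4\delta$.

*Proof.* In each case the cutoffs come from a family that is bounded in $C^{m+1}$ and is fixed before $A$. The operator $A$ is an average of Fejér operators of large degree. By (4), $v=f-g$ can be made arbitrarily small in $W^{\ell,p}$, by taking these degrees large and then $\delta'$ small. By (6), the commutators $[T_h,\chi_Q]v$ are then as small as we wish. So is $N(g-Af)$, since $g-Af$ lies in a fixed finite-dimensional space.

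*Case 1 ($d=1$, $s=m$).* Take $A=J_D$. Let $\zeta_Q\in C_c^\infty(\operatorname{int}Q)$ have values in $[0,1]$ and equal 1 outside a set of measure $\delta|Q|/2$. Let $\varsigma$ be smooth, with $|\varsigma|\le1$ and $\varsigma(x)=\operatorname{sign}x$ for $|x|\ge\delta|Q|/4$.

As $z$ moves from the left of $Q$ to its right, $\zeta_Q\,\varsigma(\cdot-z)$ moves continuously from $\zeta_Q$ to $-\zeta_Q$. So for some $z$, the cutoff $\chi_Q=\zeta_Q\,\varsigma(\cdot-z)$ satisfies $\int_Q\chi_Qg^{(m)}=0$. There is then a $Q$-periodic $u_Q$ with $u_Q^{(m)}=\chi_Qg^{(m)}$. It follows that
$$F_Q^{(m)}=\chi_Qf^{(m)}+[T_h,\chi_Q]v,$$
which gives $[t]_p\le L+\delta$.

In the other two cases we take $u_Q=0$ and fixed flat-top cutoffs $\chi_Q$.

*Case 2 ($p=2$, $s=m$).* Take $A=J_D$. Parseval's identity gives $N(f-Af)\le L$. Since $\nabla^mF_Q=\chi_Q\nabla^mv+[T_h,\chi_Q]v$, we get $[t]_2\le L+\delta$.

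*Case 3 ($p=\infty$, $\alpha>0$).* By (4) and the smoothness of $J_Df$,
$$\|T_h(f-J_Df)\|_\infty\le\min\big\{2L,\ L+C_D|h|^{1-\alpha},\ CD^{-c}|h|^{-\alpha}\big\}.$$
This exceeds $L+\delta$ only when $|h|$ lies in an interval $[a_D,b_D]$, where $a_D>0$ and $b_D\to0$ as $D\to\infty$. Choose $r\ge2L/\delta$ and large degrees $D_1<\dots<D_r$ whose intervals are disjoint. For $A=r^{-1}\sum_iJ_{D_i}$ we obtain $N(f-Af)\le L+2\delta$.

If $|h|<\operatorname{dist}(\operatorname{supp}\chi_Q,\partial Q)$, each increment of the periodic extension of $\chi_Qv$ involves only one translate. So (6) gives $\|T_hF_Q\|_\infty\le N(v)+\delta\le L+4\delta$. For larger $|h|$ we have $\|T_hF_Q\|_\infty\le C_{\chi_Q}\|v\|_{W^{m,\infty}}\le\delta$. ∎

**The estimator.** Split $Y$ into $Y_1$, with noise $(1+\delta)\varepsilon\sigma$, and $Y_2$, with noise $O(\varepsilon)$. Put $g=AY_2$. The event $\|g-Af\|_\infty>\delta'$ is negligible.

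Condition on $Y_2$. By adding independent noise to $\chi_Q(dY_1-g\,dx)+u_Q\,dx$, we obtain an observation of $F_Q$ at the constant level $(1+\delta)\varepsilon\max_Q\sigma$. Let $\hat F_Q$ be the estimator in (16). Where $|\chi_Q|=1$, set
$$\hat f=g+\chi_Q(\hat F_Q-u_Q),$$
so that $|\hat f-f|=|\hat F_Q-F_Q|$ there.

The numbers $t_Q$ are bounded. Rounding them up to positive multiples of $\delta$ leaves finitely many radii, so (16) applies uniformly. Put $\Phi_Q=\max_Q\omega\cdot\max_Q\sigma^{q\beta}$. The conditional risk on these sets is at most
$$(\kappa+o(1))\big((1+\delta)\varepsilon\big)^{q\beta}\sum_Q|Q|\,\Phi_Q\,(t_Q+\delta)^{q(1-\beta)}.$$
By Hölder's inequality, the sum is at most
$$(L+5\delta)^{q(1-\beta)}\Big(\sum_Q|Q|\,\Phi_Q^{1/(1-\gamma)}\Big)^{1-\gamma}.$$

The remaining set has measure at most $\delta$. On it we use the pilot $\tilde f=\tilde f_{j_*,0}$, computed from $Y$ after raising the noise to a constant level and splitting. Admissibility is an open condition, so Lemma 6 also holds for some $q'>q$. By Hölder's inequality this set contributes at most $C\delta^{1-q/q'}\varepsilon^{q\beta}$, with $C$ independent of $\delta$.

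To handle the negligible event, replace $\hat f$ by $\tilde f$ whenever their $L^q(\omega)$ distance exceeds 1. This does not increase the loss when $\|\tilde f-f\|_{L^q(\omega)}\le1/2$, which fails only on a negligible event. The resulting error is always at most $1+\|\tilde f-f\|_{L^q(\omega)}$. So negligible events contribute $o(\varepsilon^{q\beta})$.

Let $\varepsilon\to0$, then $\delta\to0$, and then refine the partition. This proves (1). ∎

## 7. Densities: proof of Corollary 5

Put $\varepsilon=n^{-1/2}$ and $\bar w=\int w$. We use the following theorem.

> **Nussbaum [18, Theorem 1.1].** Consider densities $g$ on $[0,1]$ that are uniformly bounded away from zero and lie in a Hölder ball of exponent greater than $1/2$. Then $n$ independent observations from $g$ are asymptotically equivalent to the observation $dZ=\sqrt g\,dx+\frac\varepsilon2\,dW$.

Hence risks for uniformly bounded losses transfer in either direction with a uniform $o(1)$ error. Since $s-1/p>1/2$, the densities in $B(L)$ lie in such a Hölder ball. Also, $\Gamma$ is bounded above and away from zero on them.

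**Lower bound.** Let $L'<L$. Draw $v$ from the prior of Proposition 8 on $B(L')$, with $\sigma^2=\bar w/w$ and $\omega=1$. Put
$$\tilde v=v-\frac{\int wv}{\bar w},\qquad f=\frac{1+\tilde v}{1+\int\tilde v}.$$
For large $n$, $f$ is a density in $B(L)$ with $\|f-1\|_\infty=O(\varepsilon^\beta)$. Thus $\Gamma(f)\to\Gamma(1)=\|\sigma^\beta\|_{1/(1-\gamma)}$. Estimators may be clipped to $1\pm O(\varepsilon^\beta)$, which makes the normalized loss bounded.

The sampling density is $g=w(1+\tilde v)/\bar w$, and
$$\sqrt g=\sigma^{-1}(1+\tilde v/2)+O(\varepsilon^{2\beta}).$$
Since $\beta>1/2$, the remainder is $o(\varepsilon)$. Up to $o(1)$ in total variation, observing $Z$ is therefore the same as observing $\tilde v\,dx+\varepsilon\sigma\,dW$. This can be simulated from $v\,dx+\varepsilon\sigma\,dW$, because $v\mapsto\tilde v$ is an orthogonal projection in $L^2(\sigma^{-2})$.

In the last model, $\int v$ and $\int wv$ can be estimated with error $O(\varepsilon)$. So an estimator of $f$ yields an estimator of $v$ whose risk is larger by at most $o(\varepsilon^\beta)$. Proposition 8 and $L'\uparrow L$ give the lower bound.

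**Upper bound.** Fix $\delta>0$. Replace each observation, with probability $\delta$, by a draw from $w/\bar w$. The new observations $X_i$ have density $g=wh$, where
$$h=(1-\delta)f/\mu+\delta/\bar w,\qquad N(h)\le L/\mu.$$
Nussbaum's theorem applies to these densities $g$.

In the Gaussian model, spend a fraction $\delta$ of the information on a kernel estimate $u$ with $\|u-\sqrt g\|_\infty=o_P(n^{-1/4})$, uniformly in $f$. This is possible because the Hölder exponent exceeds $1/2$. For the remaining data $Z$, the process $(2u\,dZ-u^2dx)/w$ has drift $h-(u-\sqrt g)^2/w$ and noise level $(1-\delta)^{-1/2}\varepsilon u/w$. The error in the drift is $o_P(\varepsilon)$, so dropping it changes the law by $o(1)$ in total variation.

The functions $\sqrt g/w$ form a totally bounded subset of $C(\mathbb T)$. The number $\mu$ is determined by $\int g/w$. So $u$ lets us choose a pair $(\sigma,L')$ from a fixed finite list such that, with probability tending to 1,
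$$u/w\le\sigma\le\sqrt g/w+\delta,\qquad L/\mu\le L'\le L/\mu+\delta.$$
Add noise to reach the profile $\sigma$, apply the estimator of Theorem 3, and transfer back to the sampling model. For each fixed $\Lambda$, we obtain $\hat h$ with
$$E\min\{2\Lambda,\ \varepsilon^{-\beta}\|\hat h-h\|_1\}\le\kappa L^{1-\beta}\,\Gamma(f)/\mu+r(\delta)+o(1),\tag{17}$$
uniformly in $f$, where $r(\delta)\to0$ as $\delta\to0$.

To remove the truncation, identify $K_j$ with its convolution kernel and let
$$\tilde h=\frac1n\sum_i\frac{K_j(\cdot-X_i)}{w(X_i)},\qquad2^j\asymp n^{1/(2s+1)}.$$
Its bias in $L^1$ is $O(2^{-js})$, and its integrated variance is $O(2^j/n)$. So $V=\varepsilon^{-\beta}\|\tilde h-h\|_1$ has a bounded second moment.

Replace $\hat h$ by $\tilde h$ when $\|\hat h-\tilde h\|_1>\Lambda\varepsilon^\beta$. If $V\le\Lambda/2$, the new normalized loss is at most the truncated loss in (17). In all cases it is at most $\Lambda+V$. So removing the truncation costs $O(1/\Lambda)$.

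Finally, let $\hat\mu$ be Cox's estimator [1], the harmonic mean of $w$ over the original sample. It satisfies $E(\hat\mu-\mu)^2=O(1/n)$. Put $\hat f=\hat\mu(\hat h-\delta/\bar w)/(1-\delta)$. By Cauchy–Schwarz,
$$E\|\hat f-f\|_1\le\frac{\mu}{1-\delta}\,E\|\hat h-h\|_1+O(\varepsilon).$$
Let $n\to\infty$, then $\Lambda\to\infty$, then $\delta\to0$. This gives the upper bound.

For $w\equiv1$, the exponent $\beta/(2(1-\gamma))=s/(2s+1-1/p)$ is at most $1/2$. Jensen's inequality gives $\Gamma(f)\le1=\Gamma(1)$. The lower bound was proved near $f=1$, so the normalization by $\Gamma$ can be dropped. ∎
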